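\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\Pol}{\mathsf{Pol}}
\newcommand{\Sph}{\mathsf{Sph}}
\newcommand{\Gor}{\mathsf{Gor}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\M}{M\"obius}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
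\newtheorem{numbered}[lemma]{$\!\!$}
\newenvironment{para}[1]{\begin{numbered}{\bfseries #1}}{\end{numbered}}

\title[The decomposition space of spherical intervals]{The decomposition space of spherical intervals: convex polytopes and $BPL$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A class of intervals closed under subintervals spans a decomposition space
inside the decomposition space of all \M{} intervals. The loop space of its
realisation is a $K$-theory in the sense of Waldhausen. We determine this
homotopy type for three classical families on which the \M{} function is a
sign. For face lattices of convex polytopes, and equally for face posets of PL
spheres, it is $\Z\times BPL$, where $BPL$ classifies stable piecewise linear
bundles. For Gorenstein$^*$ posets one further group appears, the homology
cobordism group of $3$-spheres. As a consequence, the complex of oriented convex
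polytopes, with differential given by facets and vertex figures, has as rational
homology an exterior algebra with one generator in each degree $4k+1$.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section*{Introduction}

The comultiplication of an arrow in a \M{} category, and hence its \M{}
function, can be computed in the interval formed by its factorisations. This
observation of Lawvere \cite{LM} was turned into a moduli space by
G\'alvez-Carrillo, Kock and Tonks \cite{GKT}. They showed that all \M{}
intervals, with their subdivisions, form a decomposition space $M$ (a $2$-Segal
space in the terminology of \cite{DK}), and that every \M{} decomposition space
has a classifying map to $M$. The universal \M{} function is a function on the
set of components of $M_1$.

The present paper is about the homotopy type of such classifying objects. A
class $\CC$ of bounded posets, closed under subintervals and products, spans a
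decomposition space $U^\CC\subset M$. It receives the classifying map of every
decomposition space whose intervals lie in $\CC$, so its cohomology classes are
characteristic classes for these. One can also regard $U^\CC$ as a Waldhausen
construction, in which an interval with a chosen element $x$ is an extension of
$[x,\hat1]$ by $[\hat0,x]$. We therefore write
$$K(\CC)=\Omega|U^\CC| .$$
The realisation $|U^\CC|$ is the classifying space of a very simple category: the
objects are the posets in $\CC$, and the arrows are the isomorphisms onto
subintervals.

\medskip

For Boolean lattices, $K(\CC)$ is the $K$-theory of finite sets, which is
$\Omega^\infty S^\infty$ by the Barratt--Priddy--Quillen theorem \cite{BP}. For
the class of all bounded posets it is contractible (\ref{allposets}). In between
lie the families studied in the combinatorics of polytopes,
$$\Pol\subset\Sph\subset\Gor .$$
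Here $\Pol$ consists of the face lattices of convex polytopes, $\Sph$ of the
intervals whose proper part is a PL sphere, and $\Gor$ of the intervals whose
proper part is an integral homology sphere, the Gorenstein$^*$ posets. On all of
them the \M{} function is $(-1)^{\rk}$, the reduced Euler characteristic of that
sphere. Our main result says that $K$-theory records exactly how the sphere can
vary in families.

\medskip\noindent
{\bf Theorems \ref{thm:PL} and \ref{thm:pol}.} {\em There are homotopy
equivalences
$$K(\Pol)\;\simeq\;K(\Sph)\;\simeq\;\Z\times BPL .$$}

\noindent
So the category of combinatorial types of convex polytopes, with one arrow for
each way of occurring as a face of a face figure, is a delooping of
$\Z\times BPL$. The definition involves no topology on the arrows, no
coordinates, and no subdivision maps. Convexity might lead one to expect $BO$,
but the answer is $BPL$, and the groups of exotic spheres are quotients of the
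groups $K_n(\Pol)$ (\ref{exotic}).

Let $BH$ be the classifying space for stable homology cobordism bundles, and
$\Theta$ the homology cobordism group of homology $3$-spheres.

\medskip\noindent
{\bf Theorem \ref{thm:H}.} {\em $K(\Gor)\simeq\Z\times BH$. The map
$K_n(\Sph)\to K_n(\Gor)$ is an isomorphism for $n\ne4$, and there is an exact
sequence $0\to\Z\to K_4(\Gor)\to\Theta\to0$.}

\medskip

These theorems compute the homology of a chain complex that resembles a graph
complex. Let $\Ch_n(\CC)$ be the rational vector space spanned by the oriented
intervals of rank $n$ in $\CC$. The boundary of a polytope is the signed sum of
its facets and its vertex figures.

\medskip\noindent
{\bf Theorem \ref{thm:homology}.} {\em The homology of $\Ch(\Pol)$, and that of
$\Ch(\Sph)$, is an exterior algebra with one generator in each of the degrees
$1,5,9,13,\dots$}

\medskip

Combinatorial approaches to $BPL$ and its characteristic classes are due to
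Levitt and Rourke \cite{LR}, Gaifullin \cite{Gai} and Mn\"ev \cite{Mn}. We
compare with them in \ref{comparison}.

\medskip

Here is the plan of the proof. In Section~\ref{sec:bundles} we define a bundle
over a poset $P$ to be a cell complex containing $P$ as an upper set of cells.
When $P$ is itself a cell complex this is a combinatorial form of block bundle,
but the definition also makes sense when $P$ is an interval. In
Section~\ref{sec:families} we attach to each spherical interval $A$ a space of
bundles over $A$, and prove that it is a free module of rank one over the monoid
of bundles over a point. After group completion these modules form a fibration
over $|U^\CC|$.

The main step, in Section~\ref{sec:K}, is that the total space of this fibration
is contractible. The reason is that a cell plays two roles: it can parametrise a
family of bundles, and its faces form intervals over which there are bundles. The
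outline follows Quillen's comparison of his two definitions of $K$-theory, and
the loop space theorem of Gillet and Grayson \cite{GG}. Those proofs use
pushouts, which intervals do not have. We use instead that a ball can be closed
up to a sphere by adding one cell.

Section~\ref{sec:block} identifies the fibre by means of the theory of block
bundles. Section~\ref{sec:pol} shows that bundles can be made convex, building on
an argument of Adiprasito and Izmestiev \cite{AI}. Section~\ref{sec:homology}
draws the homological consequences.

\section{Decomposition spaces of intervals}

\begin{para}{Conventions.}
Posets are finite. We write $|P|$ for the order complex of a poset, and more
generally for the classifying space of a category. Topological adjectives applied
to $P$ refer to $|P|$. An {\em interval} is a poset with a least element $\hat0$
and a greatest element $\hat1$. Its {\em proper part} is the complement of these
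two elements. The one-element poset is written $*$.

We use freely that a natural transformation induces a homotopy, and that the
classifying space of a fibred or cofibred category is the homotopy colimit of the
classifying spaces of its fibres \cite{Qu,Th}. In particular the projection is a
homotopy equivalence if the fibres are contractible.
\end{para}

\begin{para}{The $K$-theory of a class of intervals.}
Let $\CC$ be a class of intervals that contains $*$ and is closed under
isomorphisms, subintervals and products. Let $U^\CC_k$ be the groupoid of
intervals $A\in\CC$ with a chain $\hat0=x_0\le\dots\le x_k=\hat1$. Inner face
maps omit an element, outer face maps pass to a subinterval, and degeneracy maps
repeat an element. This is the part of the decomposition space $M$ of \cite{GKT}
spanned by $\CC$.

Let $\QQ(\CC)$ be the category with objects the intervals in $\CC$ and arrows the
isomorphisms onto subintervals. The groupoid of strings of $n$ arrows in
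$\QQ(\CC)$ is $U^\CC_{2n+1}$. Thus $\QQ(\CC)$ is the edgewise subdivision of
$U^\CC$, and $|\QQ(\CC)|\simeq|U^\CC|$ by \cite[Appendix 1]{Seg}. This category
is connected, and symmetric monoidal under the product. Hence
$$K(\CC):=\Omega|\QQ(\CC)|$$
is an infinite loop space. We put $K_n(\CC)=\pi_nK(\CC)$.
\end{para}

\begin{para}{Spheres and balls.}\label{settings}
Sections \ref{sec:bundles}--\ref{sec:block} apply in two settings. In the {\em PL
setting}, the words manifold, sphere and ball have their usual meaning in PL
topology \cite{RSbook}. In the {\em homology setting}, a manifold is a polyhedral
integral homology manifold \cite{MM}, a sphere is a closed manifold with the
homology of the standard sphere of the same dimension, and a ball is an acyclic
manifold. The empty set is the sphere of dimension $-1$. In both settings these
notions are PL invariant, and the following standard facts hold.
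\begin{enumerate}
\item A simplicial complex is an $n$-manifold if and only if its vertex links are
spheres or balls of dimension $n-1$. The boundary is the subcomplex of simplices
whose links are balls.
\item Links in a sphere are spheres. The join of a sphere with a sphere is a
sphere, and its join with a ball is a ball.
\item The boundary of a ball is a sphere. Two balls glued along their boundaries
form a sphere.
\item A collapsible manifold is a ball.
\end{enumerate}
\end{para}

\begin{para}{Spherical intervals.}\label{spherical}
An interval is {\em spherical} if it is $*$ or if its proper part is a sphere.
These intervals form the class $\Sph$ in the PL setting, and the class $\Gor$ in
the homology setting. A spherical interval is graded, and in rank $n\geq1$ the
sphere has dimension $n-2$. Subintervals are again spherical, because their
proper parts are links of chains.

Products are spherical too. Indeed, by Walker \cite{Wa} the proper part of a
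product of two nontrivial intervals is PL homeomorphic to the suspension of the
join of their proper parts. He also shows that
$|(X\times Y)_{<(x,y)}|\cong|X_{<x}|*|Y_{<y}|$ for any posets $X,Y$.

The class $\Pol\subset\Sph$ consists of the face lattices of convex polytopes,
including the empty polytope. Products of lattices correspond to joins of
polytopes.
\end{para}

\section{Cells and bundles}\label{sec:bundles}

\begin{para}{Cells.}\label{cells}
A {\em cell poset} is a poset $X$ such that $X_{<x}$ is a sphere for every $x$.
We put $\dim x=1+\dim X_{<x}$. A {\em cell} is a cell poset with a greatest
element. Write $\hat X$ for $X$ with a new least element $\varnothing$. Then $X$
is a cell precisely when $\hat X$ is a nontrivial spherical interval. A {\em face
inclusion} of cells is an isomorphism onto some $X_{\le x}$.

Products of cell posets are cell posets. The {\em cone} $\cone X$ is
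$\hat X\times\{0<1\}$ with its least element removed. It consists of $X$, an apex
$v$, and elements $v*x$ for $x\in X$. The cone on a point is the {\em segment}
$I=\{0,1,01\}$.

Suppose a compact polyhedron is decomposed into finitely many closed pieces with
disjoint interiors, where each piece is PL homeomorphic to the cone on its
boundary, and this boundary is a sphere and a union of pieces. By inductive
coning the polyhedron is PL homeomorphic, piece by piece, to the order complex of
the poset of pieces. So this poset is a cell poset. In this way subdivisions of
cell posets are cell posets.

An example is the {\em derived subdivision} of $X$ relative to a lower set $X_0$.
Its pieces are the nonempty joins $y*\gamma$, where
$y\in X_0\cup\{\varnothing\}$ and $\gamma$ is a possibly empty chain in
$X\setminus X_0$ lying above $y$. It is obtained by stellar subdivision at the
elements outside $X_0$, in order of decreasing dimension.
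\end{para}

\begin{para}{Base cells and complexes.}\label{base}
The {\em base cells} form the smallest class of cells that contains the point and
is closed under products and cones. They are face posets of convex polytopes, and
their faces are base cells. The category of base cells and face inclusions is
contractible, because of the natural maps $C\to\cone C\leftarrow *$.

A {\em complex} is a poset $K$ in which each $\bar\sigma:=K_{\le\sigma}$ is a
base cell. An elementary collapse of $K$ removes a pair $(\tau,\sigma)$ such that
$\sigma$ is the only element above $\tau$. Every base cell $C$ collapses to a
vertex, since cones do and the property passes to products. Coning such a
collapse shows that $\cone C$ collapses to $C$.
\end{para}

\begin{para}{Bundles.}
A {\em bundle} over a poset $P$ is a cell poset $X$ together with an
identification of $P$ with an upper set of $X$, such that every element of $X$
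lies below an element of $P$. The elements of $P$ are called {\em marked}, and
the cells $X_{\le p}$ for $p\in P$ are the {\em blocks}. The lower set
$F=X\setminus P$ is the {\em rim}. The bundle is {\em tame} if every $x\in X$ has
a least marked element $c(x)$ above it.

If $P'\subset P$ is order-convex, the lower set $X|P'$ generated by $P'$ is a
bundle over $P'$. If $X$ is tame and $P'$ is a lower set, then $X|P'$ is tame.
The product of bundles over $P$ and $P'$ is a bundle over $P\times P'$, which is
tame if both factors are. A cell poset is a bundle over itself, with empty rim.

A {\em concordance} from $X$ to $X'$ is a bundle over $P\times I$ that restricts
to $X$ over $P\times0$ and to $X'$ over $P\times1$. Bundles are {\em concordant}
if they are connected by a chain of concordances. Subdividing the rim gives a
concordant bundle, as one sees by subdividing the rim at one end of $X\times I$.

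The example to keep in mind is a complex $K$ with the bundle $K\times I^q$, in
which $\sigma$ marks the product of $\sigma$ with the whole cube. In general,
for a bundle over a complex $K$ the difference between the dimensions of $\sigma$
in $X$ and in $K$ is locally constant. We call it the {\em fibre dimension}.
\end{para}

\begin{lemma}\label{taming}
To every bundle $X$ over $P$ one can associate a tame bundle $tX$ over $P$ and a
concordance from $X$ to $tX$. The concordance is tame if $X$ is. Both
constructions commute with isomorphisms and with restriction to lower sets of
$P$.
\end{lemma}

\begin{proof}
For a cell poset $Z$ and a lower set $Z_0$, let $\Bl_{Z_0}Z$ be the set of pairs
$(\gamma,z)$, where $z\in Z\setminus Z_0$ and $\gamma$ is a possibly empty chain
in $Z_0$ lying below $z$. Put $(\gamma,z)\le(\gamma',z')$ if
$\gamma\supset\gamma'$ and $z\le z'$. Geometrically, we truncate the faces in
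$Z_0$.

Fix $z\notin Z_0$. The poset $D=(Z_{<z})\op$ is a cell poset and a sphere, and
$D\setminus Z_0$ is a lower set in it. The poset of elements strictly below
$(\varnothing,z)$ is opposite to the derived subdivision of $D$ relative to
$D\setminus Z_0$; here $z$ plays the role of the empty face of $D$. So it is a
sphere. Every element lies below some $(\varnothing,z)$, and therefore
$\Bl_{Z_0}Z$ is a cell poset.

Put $tX=\Bl_FX$, and take $\Bl_{F\times1}(X\times I)$ as the concordance. In both
cases mark the elements $(\varnothing,m)$ with $m$ marked. We have
$(\gamma,z)\le(\varnothing,m)$ if and only if $z\le m$, and all the assertions
follow from this.
\end{proof}

Applying $t$ to concordances, we see that concordant tame bundles are connected
by tame concordances.

\begin{lemma}\label{manifold}
Let $X$ be a tame bundle over $P$. Suppose there is an integer $n$ such that
$P_{>p}$ is a sphere or a ball of dimension $n-1-\dim p$ for every $p\in P$, where
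$\dim p$ is taken in $X$. Then $X$ is an $n$-manifold that collapses to $P$. Its
boundary is the lower set $\partial X$ consisting of the rim and of those $p$ for
which $P_{>p}$ is a ball.
\end{lemma}

\begin{proof}
Remove the elements of the rim one at a time, in decreasing order. When $x$ is
removed, the remaining elements above it have the least element $c(x)$. So the
link of $x$ is a cone, and the removal is a collapse of order complexes.

For the rest we use induction on the size of $X$. The link of $x$ in $|X|$ is the
join of the sphere $X_{<x}$ with $X_{>x}$. If $x$ is marked then $X_{>x}=P_{>x}$.
If $x$ is in the rim, then $X_{>x}$ is a tame bundle over $P_{\ge c(x)}$, and it
satisfies the hypothesis with $n-1-\dim x$ in place of $n$. By induction it is a
manifold of that dimension that collapses to the cone $P_{\ge c(x)}$, so it is a
ball. Hence $X$ is an $n$-manifold.

The link of a chain with greatest element $x$ is a join of spheres with $X_{>x}$.
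So the chain lies in the boundary precisely when $X_{>x}$ is a ball. These $x$
form a lower set, because the boundary is a subcomplex.
\end{proof}

The next two lemmas provide the balls that we shall close up to spheres.

\begin{lemma}\label{extension}
If a complex $K$ collapses to a subcomplex $K_0$, then every bundle over $K_0$ is
concordant to the restriction of a bundle over $K$.
\end{lemma}

\begin{proof}
Concordances can be restricted, so it is enough to treat one elementary collapse
$(\tau,\sigma)$. By Lemma~\ref{taming} we may assume that the given bundle $X$ is
tame. The complex $\Lambda=K_{<\sigma}\setminus\{\tau\}$ is a PL ball with
boundary $K_{<\tau}$. By Lemma~\ref{manifold}, $X|\Lambda$ is a collapsible
manifold, hence a ball, and the marked elements in its boundary are those of
$K_{<\tau}$. Adjoin to $X$ an element $\tau$ above $\partial(X|\Lambda)$, and then
an element $\sigma$ above $X|\Lambda$ and $\tau$. By \ref{settings}(3) the result
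is a cell poset. It is a bundle over $K$.
\end{proof}

\begin{lemma}\label{corner}
Let $A$ be a spherical interval and $D$ a base cell. Put $P=A\times D$, and let
$p=(a,\delta)\in P$ with $a\neq\hat0$. Then every tame bundle over $P_{<p}$ is a
ball, and its boundary is its rim.
\end{lemma}

\begin{proof}
Each element $(a',\delta')$ of $P_{<p}$ has a greatest element of
$\{\hat0\}\times\bar\delta$ below it, namely $(\hat0,\delta')$. As in the proof
of Lemma~\ref{manifold}, it follows that $P_{<p}$ collapses to the cone
$\{\hat0\}\times\bar\delta$. In particular $P_{<p}$ is connected, so
$\dim p'+\rk[p',p]$ is independent of $p'<p$. Each open interval $(p',p)$ is a
sphere of dimension $\rk[p',p]-2$. Now apply Lemma~\ref{manifold} and
\ref{settings}(4).
\end{proof}

\section{The category of bundles over an interval}\label{sec:families}

In this section and the next, $\CC$ is the class of spherical intervals in either
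setting, and $\QQ=\QQ(\CC)$.

\begin{para}{The categories $\TT$ and $\RR(A)$.}
An object of $\TT$ is a triple $(A,C,X)$, where $A\in\CC$, $C$ is a base cell,
and $X$ is a bundle over $A\times C$. Note that $X$ is then a cell. An arrow
$(A',C',X')\to(A,C,X)$ consists of an arrow $A'\to A$ in $\QQ$, a face inclusion
$C'\to C$, and an isomorphism of bundles $X'\cong X|(A'\times C')$. The
projection
$$\pi:\TT\longrightarrow\QQ$$
is a fibred category, with cartesian lifts given by restriction. Let $\RR(A)$ be
its fibre over $A$, and put $\RR=\RR(*)$. The {\em fibre dimension} of $(A,C,X)$
is the dimension in $X$ of $(\hat0,w)$, for any vertex $w$ of $C$.

The product, taken in all three entries, makes $\TT$ and $\pi$ symmetric
monoidal. So
$$S:=|\RR|$$
is an $E_\infty$-monoid, and $A\mapsto|\RR(A)|$ is a diagram of $S$-modules on
$\QQ\op$ with homotopy colimit $|\TT|$.

A concordance between bundles over $A\times C$ is an object of $\RR(A)$ with base
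cell $C\times I$, and it receives arrows from its two ends. Therefore
{\em naturally concordant functors into $\RR(A)$ or $\TT$ are homotopic}. For
example, $t$ is an endofunctor of $\RR(A)$ homotopic to the identity.
\end{para}

Let $V_A$ be $A\times\{0<1\}$ with its least element removed, and mark
$A\times\{1\}$. This is a tame bundle over $A$, and its restriction to
$\{\hat0\}$ is a point. If $A$ is the face lattice of a polytope, then $V_A$ is
the pyramid over that polytope, and the marked faces are those containing the
apex.

\begin{prop}\label{free}
Multiplication by $V_A$ is a homotopy equivalence $e:\RR\to\RR(A)$. Thus
$|\RR(A)|$ is a free $S$-module of rank one.
\end{prop}

\begin{proof}
Let $r:\RR(A)\to\RR$ be restriction to $\{\hat0\}$, so that $re\cong\id$. We
construct a natural concordance from $X$ to $erX$ for tame $X$. This gives
$\id\simeq t\simeq ert\simeq er$, as required.

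Put $P=A\times C\times I$. Glue $X$ and $erX$ to the two ends of $rX\times I$.
The result $W$ is a tame bundle over the lower set
$$(\{\hat0\}\times C\times I)\cup(A\times C\times\{0,1\})\subset P .$$
We extend $W$ over the remaining elements $p=(a,\sigma,01)$, $a\ne\hat0$, in
increasing order. By Lemma~\ref{corner}, $W|P_{<p}$ is a ball bounded by its rim.
Adjoin an unmarked element $h_p$ above this rim, and then adjoin $p$ above
$W|P_{<p}$ and $h_p$. By \ref{settings}(3) we get a bundle again. It is tame, with
$c(h_p)=p$. The final result does not depend on the order chosen, and it commutes
with isomorphisms and with restriction to faces of $C$.
\end{proof}

\begin{para}{From diagrams to bundles.}\label{N}
A bundle $Y$ over a complex $K$ has a {\em tautological functor} $K\to\RR$,
sending $\sigma$ to $(\bar\sigma,Y_{\le\sigma})$. We now go in the other
direction. Let $J$ be a poset and $f:J\to\RR$ a functor, $j\mapsto(C_j,X_j)$.

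Let $L$ be the complex of nonempty chains in $J$. Define
\begin{align*}
N&=\{(\alpha,\beta):\alpha\in L,\ \beta\in C_{\min\alpha}\},\\
N^+&=\{(\alpha,\beta):\alpha\in L,\ \beta\in\cone C_{\min\alpha}\},\\
Z&=\{(\alpha,x):\alpha\in L,\ x\in X_{\min\alpha}\}.
\end{align*}
In each case, $(\alpha',y')\le(\alpha,y)$ means that $\alpha'\subset\alpha$ and
that $y'$ lies below the image of $y$ under the map induced by
$\min\alpha\le\min\alpha'$.

The lower set of $(\alpha,\beta)$ is $\bar\alpha\times\bar\beta$, so $N$ and
$N^+$ are complexes. The poset $Z$ is a bundle over $N$ with blocks
$\bar\alpha\times X_\beta$, where $X_\beta$ is the block of $X_{\min\alpha}$ over
$\beta$. We identify $L$ with the subcomplex of $N^+$ formed by the pairs
$(\alpha,v)$. The projections of $N$ and $N^+$ to $L$ are fibred with contractible
fibres. Hence the maps
$$N\longrightarrow N^+\longleftarrow L\xrightarrow{\ \max\ }J$$
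are homotopy equivalences, and we use them to identify the four spaces.

The complex $N^+$ collapses to $N$: run through the chains $\alpha$ in order of
decreasing length, and collapse $\cone C_{\min\alpha}$ to $C_{\min\alpha}$. By
Lemma~\ref{extension} we can choose a bundle $Z^+$ over $N^+$ such that $Z^+|N$
is concordant to $Z$.
\end{para}

\begin{lemma}\label{represent}
The functor $f$ is homotopic to the functor $N\to\RR$ given by
$(\alpha,\beta)\mapsto(\bar\beta,X_\beta)$, and also to the tautological functor
of the bundle $Z^+|L$.
\end{lemma}

\begin{proof}
Omitting the base cells from the notation, we have natural arrows in $\RR$
$$\bar\alpha\times X_\beta\longrightarrow(\cone\bar\alpha)\times X_\beta
\longleftarrow X_\beta\longrightarrow f(\max\alpha).$$
This proves the first claim, and shows that $f$ is homotopic to the tautological
functor of $Z$. The latter is homotopic to the tautological functors of $Z^+|N$,
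$Z^+$ and $Z^+|L$ in turn.
\end{proof}

\section{The $K$-theory of spherical intervals}\label{sec:K}

Let $G$ be the group completion of $S$. Let $\TT_0\subset\TT$ be the full
subcategory of objects whose base cell is a point.

\begin{lemma}\label{T0}
The category $\TT_0$ is contractible, and $\TT$ is connected.
\end{lemma}

\begin{proof}
An object of $\TT_0$ amounts to a cell $X$ with an element $x$, the interval
being $X_{\ge x}$. An arrow $(X',x')\to(X,x)$ is a face inclusion under which
$x\le x'$. There are natural arrows
$$(X,x)\to(\cone X,x)\leftarrow(\cone X,v*x)\to(\cone X,v)\leftarrow(*,v),$$
so $\TT_0$ is contractible. Every object of $\TT$ receives an arrow from an
object of $\TT_0$, by restriction to a vertex of its base cell.
\end{proof}

\begin{prop}\label{fibration}
The inclusion $\RR\to\TT$ induces a fibre sequence of infinite loop spaces
$$G\longrightarrow|\TT|\longrightarrow|\QQ| .$$
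\end{prop}

\begin{proof}
The $E_\infty$-monoids $|\TT|$ and $|\QQ|$ are connected, so they are grouplike,
and so is the homotopy fibre of $\pi$. Hence the map from $S$ to this fibre
extends to an infinite loop map from $G$. We must show that it is an equivalence.

Extend scalars from $S$ to $G$. By Proposition~\ref{free}, each
$G\otimes_S|\RR(A)|$ is a free $G$-module of rank one, and any map between such
modules is an equivalence. The homotopy colimit of this diagram is
$G\otimes_S|\TT|$. Since all arrows of the diagram are equivalences, its homotopy
fibre over $*\in|\QQ|$ is the value $G$ of the diagram at $*$
\cite[\S1]{Qu}. Finally, $S$ acts on $|\TT|$ through the connected monoid $|\TT|$,
so it acts by equivalences. Therefore $|\TT|\to G\otimes_S|\TT|$ is an
equivalence.
\end{proof}

We now show that both $\RR\to\TT$ and $\TT\to\QQ$ are trivial, by letting the
faces of the base cell act as intervals.

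\begin{prop}\label{pinull}
The map $|\TT|\to|\QQ|$ is null-homotopic.
\end{prop}

\begin{proof}
Let $\TT^\flat$ be the category of quadruples $(A,C,X,\rho)$ with $\rho\in C$. An
arrow $(A',C',X',\rho')\to(A,C,X,\rho)$ is an arrow of $\TT$ under which
$\rho\le\rho'$. The projection $\TT^\flat\to\TT$ is cofibred with contractible
fibres $C\op$, so it is a homotopy equivalence. On $\TT^\flat$ we have natural
arrows in $\QQ$
$$A\longrightarrow A\times\hat C\longleftarrow A\times C_{\ge\rho}
\longrightarrow\hat X\longleftarrow * .$$
The first is $a\mapsto(a,\varnothing)$. The third is the inclusion of the
interval of $X$ above $(\hat0,\rho)$. The last picks out $\varnothing$.
\end{proof}

\begin{prop}\label{iotanull}
For every poset $J$ and every functor $f:J\to\RR$, the composite
$|J|\to|\RR|\to|\TT|$ is null-homotopic.
\end{prop}

\begin{proof}
We use the notation of \ref{N}. Let $\Gamma^+$ be the poset of triples
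$(\rho,\alpha,\beta)$, where $(\alpha,\beta)\in N^+$ and $\rho$ is a nonempty
subset of $\alpha$. It is ordered as $N^+$ in the last two entries and by reverse
inclusion in the first. Let $\Gamma$ and $\Gamma_L$ be the parts lying over $N$
and over $L$. The three projections $\Gamma^+\to N^+$, $\Gamma\to N$ and
$\Gamma_L\to L$ are cofibred with contractible fibres. Hence the inclusions
$\Gamma\to\Gamma^+\leftarrow\Gamma_L$ are homotopy equivalences.

A bundle $W$ over $N^+$ defines a functor
$$\Phi_W:\Gamma^+\to\TT,\qquad
(\rho,\alpha,\beta)\longmapsto
\bigl([\rho,\alpha],\ \bar\beta,\ W|([\rho,\alpha]\times\bar\beta)\bigr).$$
Here the Boolean lattice $[\rho,\alpha]$ is the interval, and $\bar\beta$ is the
base cell. In the same way a bundle over $N$ defines a functor on $\Gamma$, and
concordant bundles define homotopic functors.

On $\Gamma_L$ we have $\beta=v$, so $\Phi_{Z^+}$ maps $\Gamma_L$ into $\TT_0$. By
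Lemma~\ref{T0} it is null-homotopic on $\Gamma_L$, hence on $\Gamma^+$ and on
$\Gamma$. It follows that $\Phi_Z$ is null-homotopic. On the other hand,
$$\Phi_Z(\rho,\alpha,\beta)=
\bigl([\rho,\alpha],*,\bar\alpha\bigr)\times\bigl(*,\bar\beta,X_\beta\bigr)$$
in the monoidal category $\TT$. The first factor is a functor into $\TT_0$, which
is contractible and contains the unit object. So $\Phi_Z$ is homotopic to the
second factor, and this is homotopic to $f$ by Lemma~\ref{represent}.
\end{proof}

\begin{theorem}\label{thm:gp}
The category $\TT$ is contractible. Consequently $K(\CC)$ is equivalent, as an
infinite loop space, to the group completion $G$ of $|\RR|$.
\end{theorem}

\begin{proof}
By simplicial approximation \cite{Kan}, a map from a finite simplicial complex to
$|\RR|$ is homotopic to a functor on the face poset of a subdivision. So by
Proposition~\ref{iotanull}, the map $S\to|\TT|$ vanishes on homology in positive
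degrees. The group completion theorem \cite{MS} gives
$H_*(G)=H_*(S)[\pi_0S^{-1}]$, and $\pi_0S$ acts trivially on $H_*(|\TT|)$. Hence
$G\to|\TT|$ also vanishes on homology in positive degrees.

But $G\to|\TT|$ has a section up to homotopy, by Propositions \ref{fibration} and
\ref{pinull}. So $|\TT|$ is acyclic. Being a connected $H$-space, it is
contractible. The last statement follows from Proposition~\ref{fibration}.
\end{proof}

Without the condition on spheres, the same method gives nothing but a point.

\begin{prop}\label{allposets}
The decomposition space of all finite bounded posets has contractible
realisation.
\end{prop}

\begin{proof}
Define $\TT$ as before, but let $A$ be any interval, and drop the requirement
that a bundle be a cell poset. The proof of Proposition~\ref{pinull} is
unchanged. For a bundle $X$ over $P=A\times C$, the subposet
$(X\times\{0,01\})\cup(P\times\{1\})$ of $X\times I$ is a natural concordance
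from $X$ to $P$. So the identity of $\RR(A)$ factors up to homotopy through the
contractible category of base cells. Thus $\pi$ has contractible fibres. It is a
homotopy equivalence and it is null-homotopic, so its target is contractible.
\end{proof}

\section{Block bundles}\label{sec:block}

It remains to identify $G$. We first state the classification results that we
need.

\begin{para}{PL block bundles \cite{RS1,RS3}.}\label{RS}
A {\em $q$-block bundle} over a complex $K$ is a polyhedron $E\supset|K|$ covered
by balls $E_\sigma$, $\sigma\in K$, with disjoint interiors. Each pair
$(E_\sigma,|\bar\sigma|)$ is an unknotted ball pair of codimension $q$, and
$E_\sigma\cap E_\tau$ is the union of the blocks over the common faces of
$\sigma$ and $\tau$. An isomorphism is a PL homeomorphism that preserves the
blocks and fixes $|K|$.

Rourke and Sanderson prove that every block bundle over a single cell is
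isomorphic to the product with $I^q$. They construct a space
$B_q=B\widetilde{PL}_q$ such that the set $\Iso_q(K)$ of isomorphism classes is in
bijection with $[|K|,B_q]$. Under this bijection, restriction to a subcomplex
corresponds to composition with the inclusion, and the product with another
complex corresponds to composition with the projection. Multiplying the blocks by
$I$ gives maps $B_q\to B_{q+1}$, whose homotopy colimit $B_\infty$ is $BPL$.
\end{para}

\begin{para}{Homology cobordism bundles \cite{MM,Mar}.}\label{MM}
A {\em homology cobordism $S^{q-1}$-bundle} over $K$ is a polyhedron $E$ covered
by subpolyhedra $E(\sigma)$, which intersect according to the same rule. Each
$E(\sigma)$ is a homology manifold of dimension $\dim\sigma+q-1$ with boundary
$E(\partial\sigma)$, and over each closed cell $E$ is required to be isomorphic
to the product with $S^{q-1}$. Here an isomorphism is a compatible family of
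homology cobordisms, one for each cell. Equivalently, it is a bundle over
$K\times I$.

In the homology setting we write $\Iso_q(K)$ for the set of isomorphism classes of
these bundles. Martin and Maunder prove that $\Iso_q(K)\cong[|K|,B_q]$ for a
space $B_q=BH(q)$, with the same formal properties as in \ref{RS}. The homotopy
colimit $B_\infty$ is called $BH$. Martin proves that the homotopy fibre of
$BPL\to BH$ is $K(\Theta,3)$, where $\Theta$ is the group of oriented PL homology
$3$-spheres modulo those that bound acyclic PL $4$-manifolds.
\end{para}

\begin{lemma}\label{compare}
Let $K$ be a complex and $q\ge3$. In either setting, the concordance classes of
bundles over $K$ of fibre dimension $q$ correspond bijectively to the elements of
$\Iso_q(K)$. The bijection is compatible with restriction, with products with
complexes, and with stabilisation.
\end{lemma}

\begin{proof}
By Lemma~\ref{taming} we may use tame bundles and tame concordances throughout.
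The compatibilities will be clear from the construction.

{\em The PL setting.} For tame $X$ put $E=|X|$ and $E_\sigma=|X_{\le\sigma}|$.
The ball pair $(E_\sigma,|\bar\sigma|)$ is proper and of codimension at least
three, so it is unknotted by Zeeman's theorem \cite{Ze}. Tameness gives the
condition on intersections. So $E$ is a block bundle. The two ends of a block
bundle over $K\times I$ are isomorphic, so the class of $E$ depends only on the
concordance class of $X$.

Conversely, let $E$ be a block bundle, and let $\dot E$ be the complement of the
interiors of the blocks. By triviality over cells, $\dot E$ is a subpolyhedron.
Triangulate it so that each $\dot E\cap E_\sigma$ is a subcomplex. The simplices
and the blocks then form a tame bundle $X$. An unknotted ball pair is the cone on
its boundary pair, so inductive coning gives an isomorphism $E\cong|X|$. Finally,
if tame bundles $X$ and $X'$ give the same block bundle $E$, their rims are two
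decompositions of $\dot E$. These have a common subdivision, so $X$ and $X'$ are
concordant.

{\em The homology setting.} For tame $X$ with rim $F$, put
$E(\sigma)=|F\cap X_{\le\sigma}|$. By Lemma~\ref{manifold}, $X|K_{<\sigma}$ is a
manifold with boundary $E(\partial\sigma)$ that collapses to $\partial\sigma$. It
has codimension zero in the sphere $X_{<\sigma}$, and $E(\sigma)$ is the
complement of its interior. Apply Alexander duality to this sphere and to its
links. We find that $E(\sigma)$ is a manifold with boundary $E(\partial\sigma)$,
and that it has the homology of $S^{q-1}$, generated by a meridian of
$\partial\sigma$. In particular the inclusions $E(\tau)\to E(\sigma)$ are
homology equivalences, and tame concordances give families of homology
cobordisms.

We check triviality over a base cell $C$, which collapses to a vertex $w$. The
block $X_{\le w}$ is concordant to a simplex $\Delta^q$: subdivide one end of
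$X_{\le w}\times I$ barycentrically, and mark one $q$-simplex at that end. Since
$C\times I$ collapses to $(C\times\{0,1\})\cup(w\times I)$, Lemma~\ref{extension}
shows that $X|C$ is concordant to $C\times\Delta^q$. So $E$ is a homology
cobordism bundle.

Conversely, triangulate a homology cobordism bundle $E$, and adjoin each
$\sigma\in K$ above the simplices of $E(\sigma)$, keeping the order of $K$. Call
the result $X$. Inductively $X|K_{<\sigma}$ is a tame bundle, and hence a
manifold with boundary $E(\partial\sigma)$. So $X_{<\sigma}$, which is its union
with $E(\sigma)$, is a closed manifold. It is the homotopy pushout of
$\partial\sigma\leftarrow E(\partial\sigma)\to E(\sigma)$, and by triviality over
$\bar\sigma$ it has the homology of $\partial\sigma*S^{q-1}$. Thus $X$ is a tame
bundle. Applied over $K\times I$, this construction turns isomorphisms into
concordances. The two constructions are mutually inverse up to subdivision of the
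rim.
\end{proof}

Let $\RR_q\subset\RR$ be the part of fibre dimension $q$.

\begin{prop}\label{classify}
For $q\ge3$ there is a bijection $\theta:[J,|\RR_q|]\to[J,B_q]$, natural in the
compact polyhedron $J$ and compatible with stabilisation. It sends the
tautological functor of a bundle to the class of that bundle.
\end{prop}

\begin{proof}
For a functor $f:J\to\RR_q$ on a poset, let $\theta(f)$ be the class of the
bundle $Z$ of \ref{N} in $\Iso_q(N)\cong[|J|,B_q]$. This clearly commutes with
restriction to subposets of $J$. It therefore commutes with any map of posets
$g:J'\to J$. Indeed, the mapping cylinder $J'\sqcup J$, in which $j'\le j$ if
$g(j')\le j$, contains $J'$ and has $J$ as a deformation retract, and $f$ extends
over it. By simplicial approximation, maps to $|\RR_q|$ and homotopies between
them are represented by functors on subdivisions. So $\theta$ is well defined on
homotopy classes, and natural.

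Suppose $f$ is the tautological functor of a bundle $Y$ over a complex $K$. Then
$N$ is a subcomplex of $L\times K$, and $Z$ is the restriction of $L\times Y$. So
the class of $Z$ is the pullback of that of $Y$ along
$(\alpha,\beta)\mapsto\beta$. This map is homotopic to
$(\alpha,\beta)\mapsto\max\alpha$, and hence $\theta(f)$ is the class of $Y$.

By Lemma~\ref{compare}, $\theta$ is therefore surjective. For injectivity,
represent two maps by functors on the same poset $J$. By Lemma~\ref{represent}
they are homotopic to the tautological functors of two bundles over $L$. If the
values of $\theta$ agree, these bundles are concordant by Lemma~\ref{compare}, and
then their tautological functors are homotopic.
\end{proof}

\begin{theorem}\label{thm:PL}
There is a homotopy equivalence $K(\Sph)\simeq\Z\times BPL$.
\end{theorem}

\begin{proof}
The argument is valid in both settings. Regard $I$ as a bundle over the point.
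Let $S_\infty$ be the telescope of the spaces $|\RR_q|$ under multiplication by
$I$. Proposition~\ref{classify} gives a natural bijection
$[J,S_\infty]\cong[J,B_\infty]$ for compact polyhedra $J$. The space $S_\infty$
is equivalent to a countable CW complex. Exhausting it by finite subcomplexes and
extending homotopies, we obtain a map $\gamma:S_\infty\to B_\infty$ that induces
this bijection.

In particular $S_\infty$ is connected, and $\gamma$ induces bijections on the
sets of $\pi_1$-orbits in all homotopy groups. The trivial element is an orbit by
itself, so $\gamma$ is injective on homotopy groups. Since $\pi_1B_\infty=\Z/2$,
it is bijective on $\pi_1$. Then its image in $\pi_n$ is invariant under $\pi_1$
and meets every orbit, so $\gamma$ is surjective on $\pi_n$. Hence $\gamma$ is a
homotopy equivalence.

The spaces $|\RR_q|$ are connected for $q\ge3$, so every element of $\pi_0S$
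divides a power of $I$. By the group completion theorem, in the form given in
\cite{RW}, the map $\Z\times S_\infty\to G$ is acyclic. It is a homotopy
equivalence because $\pi_1S_\infty$ is abelian. Now apply Theorem~\ref{thm:gp}.
\end{proof}

The product of bundles corresponds to the cartesian product of block bundles. So
for maps from compact polyhedra, the equivalence takes the sum in $K$-theory to
the Whitney sum.

\begin{theorem}\label{thm:H}
There is a homotopy equivalence $K(\Gor)\simeq\Z\times BH$. The map
$K_n(\Sph)\to K_n(\Gor)$ is an isomorphism for $n\neq4$, and there is an exact
sequence
$$0\longrightarrow\Z\longrightarrow K_4(\Gor)\longrightarrow\Theta
\longrightarrow0 .$$
\end{theorem}

\begin{proof}
The first statement is the preceding proof in the homology setting. A PL bundle
is also a bundle in the homology setting, and its rim is the sphere bundle of the
associated block bundle. So on homotopy groups the map $K(\Sph)\to K(\Gor)$ is
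the one induced by $BPL\to BH$. The rest follows from Martin's theorem
(\ref{MM}), since $\pi_3BPL=0$ and $\pi_4BPL=\Z$.
\end{proof}

\section{Convex polytopes}\label{sec:pol}

We now work in the PL setting. A cell is {\em polytopal} if it is the poset of
nonempty faces of a convex polytope. Let $\TT'\subset\TT$ be the full subcategory
of triples $(A,C,X)$ with $X$ polytopal. It is symmetric monoidal, and it is
fibred over $\QQ(\Pol)$. We denote its fibres by $\RR'(A)$.

Closing up a ball by a single cell destroys convexity, so the proofs of
Sections~\ref{sec:families} and \ref{sec:K} do not all apply to $\TT'$. We shall
instead deform $\RR(A)$ into $\RR'(A)$.

\begin{para}{Subdividing the rim.}
For a tame bundle $X$, let $dX$ be the tame bundle obtained by barycentric
subdivision of the rim $F$. There is a natural concordance from $X$ to $dX$: in
$X\times I$, replace the rim $F\times I$ by its derived subdivision relative to
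$F\times0$.
\end{para}

\begin{lemma}\label{stellar}
Let $X$ be a bundle that is a polytopal cell.
\begin{enumerate}
\item If $X$ is tame, a stellar subdivision of its rim gives a polytopal cell.
\item If $X$ is tame, then $dX$ and the concordance from $X$ to $dX$ are
polytopal.
\item The bundle $tX$ and the concordance from $X$ to $tX$ are polytopal.
\end{enumerate}
\end{lemma}

\begin{proof}
Realise $X$ by a polytope $\Pi$, and let $x$ be a face in the rim. A face
containing $x$ is marked precisely when it contains $c(x)$. Choose points $z$ and
$z'$ in the relative interiors of $x$ and $c(x)$, and put
$u=z+\varepsilon(z-z')$ for small $\varepsilon>0$. Then $u$ lies in the
hyperplanes of the facets containing $c(x)$, beyond the other facets containing
$x$, and beneath all remaining facets.

By the beneath--beyond theorem \cite[Theorem 5.2.1]{Gr}, the convex hull of $\Pi$
and $u$ has three kinds of faces. They are the faces of $\Pi$ not containing $x$;
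the convex hulls of $u$ with the faces containing $c(x)$; and the pyramids with
apex $u$ over those faces $y\not\supset x$, possibly empty, for which $y\vee x$
does not contain $c(x)$. This is the stellar subdivision of the rim at $x$, which
proves (1).

Stellar subdivision of the rim preserves tameness, and $X\times I$ is polytopal.
So (2) follows by iteration. The special case of (1) in which only $\Pi$ is
marked says that stellar subdivisions of the boundary of a polytope are
polytopal. By the proof of Lemma~\ref{taming}, the operation $\Bl$ amounts to a
sequence of these on the polar polytope. This proves (3).
\end{proof}

\begin{prop}\label{convexify}
Let $A\in\Pol$, and let $X$ be a tame bundle over $A\times C$ of fibre dimension
$q\ge3$. Then $d^mX$ is polytopal for all large $m$.
\end{prop}

\begin{proof}
By Lemma~\ref{stellar} it is enough to find one such $m$.

{\em Step 1: a convex model.} Put $X_0=V_A\times C\times I^q$. We construct a PL
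homeomorphism $|X|\to|X_0|$ that preserves the blocks. Over $\{\hat0\}\times C$ it
exists because block bundles over a cell are trivial. We extend it over the other
elements $p$ of $P=A\times C$ in increasing order. By tameness, the block over
$p$ meets the earlier blocks in $X|P_{<p}$. By Lemma~\ref{corner} this is a ball,
of codimension zero in the sphere $X_{<p}$. The closure of its complement is a
ball as well, by Newman's theorem \cite[Chapter 3]{RSbook}. The same holds for
$X_0$. So we can extend by coning, first over the complementary ball and then
over the block.

Realise $X_0$ as a polytope $\Pi=\Pi_A\times\Pi_C\times[-1,1]^q$, where $\Pi_A$
is a pyramid with apex at the origin. For a point $u=(x,y,z)$ put
$u^\lambda=(\lambda x,y,\lambda z)$. Each marked facet is defined by a homogeneous
linear inequality in $x$, or by an inequality in $y$ alone. So for $\lambda>0$
the map $u\mapsto u^\lambda$ preserves both its hyperplane and its open
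half-space. Each unmarked facet is defined by $\ell\le1$, with $\ell$ a
homogeneous linear function of $(x,z)$. The rim $F_0$ is the union of the
unmarked facets, and the homeomorphism carries the rim $F$ of $X$ onto it.

{\em Step 2: a convex function.} This step is the argument of \cite{AI}. It rests
on Zeeman's lemma, recalled there: given two triangulations of a polyhedron, some
iterated derived subdivision of the first refines the second. (The subdivision
points may be chosen freely; the combinatorial type is that of an iterated
barycentric subdivision.) Using the lemma three times, choose an iterated derived
subdivision $F_1$ of $F$ that is mapped to a linear triangulation refining $F_0$;
an iterated derived subdivision $F_2$ of $F_0$ refining $F_1$; and an iterated
derived subdivision $F_3$ of $F_1$ refining $F_2$.

Call a function that is linear on the simplices of a triangulation {\em strictly
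convex} on a polytope if it is strictly convex across every wall inside that
polytope. There is a function $\varphi_2$, linear on the simplices of $F_2$, that
is strictly convex on each face of $F_0$. To get it, subtract successively
smaller multiples of the tent functions of the stellar subdivisions leading from
$F_0$ to $F_2$. Likewise there is a function $\varphi_3$, linear on the simplices
of $F_3$, that is strictly convex on each simplex of $F_1$.

Consider a wall of $F_3$ inside a face of $F_0$. If it lies in a wall of $F_1$,
then it lies in a wall of $F_2$, and $\varphi_2$ is strictly convex across it.
Otherwise $\varphi_3$ is strictly convex across it and $\varphi_2$ is convex. So
for small $\delta>0$, the function $\varphi=\varphi_2+\delta\varphi_3$ is strictly
convex with respect to $F_3$ on each face of $F_0$. Replacing the rim of $X_0$ by
$F_3$ gives a bundle $X_3$ isomorphic to some $d^mX$.

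{\em Step 3: moving the vertices.} For each vertex $u$ of $F_3$ put
$u'=u^{1-\varepsilon\varphi(u)}$, and let $\Pi'$ be the convex hull of the points
$u'$. We claim that $\Pi'$ realises $X_3$ for small $\varepsilon>0$.

Let $s$ be a simplex of $F_3$, contained in an unmarked facet $\{\ell=1\}$. By
strict convexity there is an affine function $a$ such that $\varphi\ge a$ on this
facet, with equality exactly on $s$. Put $b=1-\ell-\varepsilon a$. For vertices
$u$ outside the facet, $b(u')=1-\ell(u)+O(\varepsilon)$ is positive. For vertices
in the facet,
$$b(u')=\varepsilon\bigl(\varphi(u)-a(u)\bigr)+O(\varepsilon^2).$$
The vertices of $s$ are affinely independent, so we can change $b$ by
$O(\varepsilon^2)$ to make it vanish at their images. It is then positive at all
other $u'$. So the images of the vertices of $s$ span a face of $\Pi'$. By
Step~1, the inequalities of the marked facets remain valid for $\Pi'$, with
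equality at the same vertices. So the vertices in each marked face also span a
face of $\Pi'$.

The elements of $X_3$ are ordered by inclusion of their vertex sets. We have thus
embedded $\hat X_3$ in the face lattice of $\Pi'$. Since
$\dim\Pi'\le\dim\Pi$, the two posets have the same rank, and the embedding
preserves ranks. In both, every interval of rank two has four elements. Any two
maximal chains in a face lattice are connected by changing one element at a time.
Hence the embedding is surjective.
\end{proof}

\begin{cor}\label{polfibre}
For $A\in\Pol$, the inclusion $\RR'(A)\to\RR(A)$ is a homotopy equivalence in
each fibre dimension $q\ge3$.
\end{cor}

\begin{proof}
The endofunctor $d^mt$ is homotopic to the identity. By Lemma~\ref{stellar} the
homotopy preserves $\RR'(A)$. By Proposition~\ref{convexify}, any finite set of
objects of fibre dimension $q\geq3$ is sent into $\RR'(A)$ when $m$ is large. So
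all relative homotopy groups vanish.
\end{proof}

\begin{theorem}\label{thm:pol}
The inclusion $\QQ(\Pol)\to\QQ(\Sph)$ is a homotopy equivalence. Hence
$K(\Pol)\simeq\Z\times BPL$.
\end{theorem}

\begin{proof}
Put $S'=|\RR'(*)|$, and let $G'$ be its group completion. By
Corollary~\ref{polfibre} and the group completion theorem, $G'\to G$ is a
homology equivalence of infinite loop spaces, hence an equivalence.

The bundle $V_A$ is polytopal for $A\in\Pol$. By Proposition~\ref{free} and
Corollary~\ref{polfibre}, multiplication by $V_A$ is a map of $S'$-modules
$S'\to|\RR'(A)|$ that is an equivalence in fibre dimensions at least three. For
either module, the inclusion of the part of fibre dimension at least three
becomes an equivalence after extending scalars to $G'$, because multiplication by
$I^3$ factors through it. So $G'\otimes_{S'}|\RR'(A)|$ is free of rank one.

The proofs of Lemma~\ref{T0} and Proposition~\ref{pinull} use only cones,
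products and subintervals, so they apply to $\TT'$. The proof of
Proposition~\ref{fibration} now gives a fibre sequence
$G'\to|\TT'|\to|\QQ(\Pol)|$, which maps to the fibre sequence for $\Sph$. The
null-homotopies of the two projections are compatible.

A point of the homotopy fibre consists of a point of the total space and a path
in the base. Together with the null-homotopy it determines a loop in the base. We
obtain maps $r':G'\to K(\Pol)$ and $r:G\to K(\Sph)$, compatible with the
inclusions. Each is a retraction of the connecting map, up to translation by a
fixed loop. By Theorem~\ref{thm:gp}, $r$ is an equivalence. So the composite
$$G'\xrightarrow{\ r'\ }K(\Pol)\longrightarrow K(\Sph)$$
is an equivalence. Thus $r'$ has both a left and a right homotopy inverse, and
both maps are equivalences. The theorem follows, since the two categories are
connected.
\end{proof}

\begin{para}{Exotic spheres.}\label{exotic}
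By Hirsch and Mazur \cite{HM}, for $n\geq1$ there are exact sequences
$$0\to\pi_nBO\to\pi_nBPL\to\pi_{n-1}(PL/O)\to0 .$$
The last group vanishes for $n\le7$. For $n\geq8$ it is the finite group of
homotopy $(n-1)$-spheres of Kervaire and Milnor \cite{KM}. So the groups
$K_n(\Pol)$ for $n=0,\dots,7$ are
$$\Z,\quad\Z/2,\quad\Z/2,\quad0,\quad\Z,\quad0,\quad0,\quad0,$$
and $K_8(\Pol)$ is an extension of $\Z/28$ by $\Z$. All the groups $K_n(\Pol)$
are finitely generated. In contrast $K_4(\Gor)$ is not, because $\Theta$ has
infinite rank by a theorem of Furuta \cite{Fu}.
\end{para}

\section{The complex of oriented intervals}\label{sec:homology}

\begin{para}{Oriented intervals.}
Let $\CC$ be one of $\Pol$, $\Sph$, $\Gor$, and let $A\in\CC$ have rank $n$. Let
$\Tw A$ be the poset of subintervals of $A$, ordered by inclusion. For $n\geq1$,
the poset of proper subintervals is PL homeomorphic to the suspension of the
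proper part of $A$ \cite{Wa}. So $\Tw A$ is a cell of dimension $n$. Its facets
are the subintervals $[a,\hat1]$ and $[\hat0,c]$, where $a$ is an atom and $c$ is
a coatom.

An {\em orientation} of $A$ is an orientation of this cell. Let $\Ch_n(\CC)$ be
the rational vector space generated by the isomorphism classes of oriented
intervals of rank $n$, where reversing the orientation changes the sign. Put
$$\partial A=\sum_{a\ \mathrm{atom}}[a,\hat1]
+\sum_{c\ \mathrm{coatom}}[\hat0,c],$$
each term carrying the boundary orientation. For a polytope of dimension $n-1$,
the terms are its vertex figures and its facets.
\end{para}

\begin{theorem}\label{thm:homology}
We have $H_*(\Ch(\CC))\cong H_*(|U^\CC|;\Q)$. For $\CC=\Pol$ and $\CC=\Sph$ this
is an exterior algebra with one generator in each degree $4k+1$, $k\ge0$. For
$\CC=\Gor$ it is the tensor product of this algebra with the exterior algebra on
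$\Theta\otimes\Q$, placed in degree $5$.
\end{theorem}

\begin{proof}
Filter $\QQ(\CC)$ by rank. An arrow between intervals of the same rank is
invertible, and the slice category over $A$ is equivalent to $\Tw A$. So the
$n$th stage of the filtration is obtained from the previous one by attaching, for
each isomorphism class of rank $n$, the homotopy orbits of $\Aut A$ on the cell
$|\Tw A|$ relative to its boundary. The groups $\Aut A$ are finite. The rational
homology of the $n$th stage relative to the previous one is therefore
concentrated in degree $n$, where it is $\Ch_n(\CC)$. By naturality for the
filtered functors $\Tw A\to\QQ(\CC)$, the connecting map is the cellular boundary
$\partial$. This proves the first statement.

The space $|\QQ(\CC)|$ is a connected infinite loop space. Its rational homology
is thus the free graded-commutative algebra on its rational homotopy groups,
which in degree $n+1$ are $K_n(\CC)\otimes\Q$. By \ref{exotic}, the rational
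homotopy groups of $\Z\times BPL$ are $\Q$ in each degree $4k$ and zero
otherwise. Now use Theorems \ref{thm:PL}, \ref{thm:pol} and \ref{thm:H}.
\end{proof}

Thus the dimension of $H_n(\Ch(\Pol))$ is the number of partitions of $n$ into
distinct parts congruent to $1$ modulo $4$. The generator in degree $1$ is the
point. The next one is a linear combination of $4$-dimensional polytopes, and it
corresponds to the first Pontryagin class. On the other hand $H_5(\Ch(\Gor))$ is
infinite-dimensional.

\begin{para}{Comparison with earlier work.}\label{comparison}
Levitt and Rourke \cite{LR} used a combinatorial classifying space for block
bundles to prove that local formulae for PL characteristic classes exist.
Gaifullin \cite{Gai} considered the complex of oriented simplicial PL spheres,
with the sum of the vertex links as differential, and showed that its rational
cohomology is the polynomial ring on the Pontryagin classes. That differential
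is the first half of $\partial$. Theorem~\ref{thm:homology} is a two-sided
counterpart of his theorem, for arbitrary cell spheres and for polytopes. It is
the rational part of an integral statement about a delooping of $\Z\times BPL$,
and this is why the generators move from degree $4k$ to degree $4k+1$.

Mn\"ev \cite{Mn} proved that, for a compact PL manifold $X$, the category of
abstract ball complexes on $X$ and their assembly maps is a model for $BPL(X)$,
and he gave a similar model for $BPL_n$. His results are unstable, and in that
respect finer than ours. His arrows are inverse to subdivisions, and they are
defined by the existence of a PL homeomorphism. The category $\QQ(\Pol)$ has no
such arrows, and subdivisions appear only in the proofs. The idea of describing a
bundle by its blocks alone, and of extending it over collapses, comes from Casson
\cite{Cas} and from Buoncristiano, Rourke and Sanderson \cite{BRS}.

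The filtration by rank goes back to Quillen. Brown, Chan, Galatius and Payne
\cite{BCGP} use such filtrations in their study of graph complexes and of the
cohomology of arithmetic groups, and analogous complexes of matroids are studied
in \cite{BBZ}. The space $K(\Pol)$ should not be confused with scissors
congruence $K$-theory \cite{Zak} or with the polyhedral $K$-theory of Bruns and
Gubeladze \cite{BG}, both of which depend on geometric realisations of the
polytopes.

We leave two questions open. Theorem~\ref{thm:gp} identifies the infinite loop
structure of $K(\Sph)$ with the one given by products of bundles, but we have
compared it with the usual structure on $\Z\times BPL$ only at the level of
Whitney sums. And we do not know whether there is a natural class of intervals
whose $K$-theory is $\Z\times BO$.
\end{para}

\end{document}
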